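\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tree}{\mathbb{T}}
\newcommand{\graph}{\mathscr{G}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\esp}{\mathbb{E}}
\DeclareMathOperator{\Proba}{\mathbb{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\title[Green function cascades and Poisson statistics]{Green function cascades on graphs of large girth and Poisson statistics up to the mobility edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Anderson model on regular graphs. On the tree the Green function is a multiplicative cascade, and the sharp criterion for localization is the summability of one of its moments of order less than~1. We show that, at every energy where this criterion is met, exponential localization holds on all regular graphs of large enough girth, finite or infinite. At the same energies, the eigenvalues on a random regular graph have Poisson statistics. This was known only under a decay much faster than summability. The proof rests on a linear smoothing inequality for the Green function, whose weights are supplied by a second cascade built in the same scenery.
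\end{abstract}

\maketitle

\section{Introduction}

Barral and Peyri\`ere~\cite{BP} handle a nonlinear equation in law by reading it as a linear smoothing equation whose weights come from another cascade, and they compare two cascades by building them in the same random scenery. A similar linear relation appears in this work, on a problem which they do not consider: the level statistics of the Anderson model on regular graphs.

Fix an integer $K\ge2$. On a graph with adjacency operator $\mathsf A$, consider $H=\mathsf A+V$, where the $V_x$ are independent real variables with a common density~$p$. Writing $\jb{t}=1+|t|$, we assume that
\begin{equation}\label{hyp}
p \text{ is continuous almost everywhere,}\qquad \sup_t\,\jb{t}^kp(t)<\infty\quad\text{for all }k.
\end{equation}
The uniform and Gaussian laws qualify. Set $G(z)=(H-z)^{-1}$, with entries $G(x,y;z)$. Let $\tree$ be the $(K+1)$-regular tree and $o$ one of its vertices. We say that $E\in\mathbb R$ is \emph{subcritical} if, for some $s\in(0,1)$,
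\begin{equation}\label{sub}
\liminf_{\eta\downarrow0}\ \sum_{w\in\tree}\esp|G_\tree(o,w;E+\mi\eta)|^s<\infty .
\end{equation}
By the work of Aizenman and Warzel~\cite{AW2}, recalled in Section~\ref{examples}, this condition describes the localized phase of the tree up to its critical boundary, the mobility edge.

Balls of $\tree$ are poor finite models of $\tree$. They are dominated by their boundary, and their eigenvalues have Poisson statistics even where the spectrum of the tree is absolutely continuous~\cite{AW1}. One is thus led to random regular graphs, for which one expects Poisson statistics in the localized phase and GOE statistics in the other one; see \cite{AW1,Wa}. Geisinger~\cite{Ge} obtained Poisson statistics when the fractional moments decay at a rate which is a large multiple of $\log K$, as they do at very strong disorder. Liu and Lopatto~\cite{LL} transferred to random regular graphs the phase diagram of~\cite{AL}, for Gaussian disorder and large degree. GOE statistics at weak disorder are the subject of~\cite{OA}. As far as we know, the Poisson statement remained open between Geisinger's regime and the mobility edge.

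The obstacle is the growth of the graph. The usual finite volume criteria~\cite{ASFH}, and Minami's decomposition into boxes~\cite{Mi}, lose powers of the size of a sphere. Near the mobility edge the moments decay barely faster than the spheres grow, so no such loss can be afforded.

We prove two results, for every subcritical energy $E$.
\begin{enumerate}
\item On every $(K+1)$-regular graph of large enough girth, and for all $z$ close to $E$, one has $\sum_y\e^{\mu d(x,y)}\esp|G(x,y;z)|^s\le C$, where $\mu>0$ and $C$ do not depend on the graph (Theorem~\ref{loc}). No expansion or symmetry is assumed.
\item On a random $(K+1)$-regular graph with $N$ vertices, the eigenvalues near $E$, magnified by $N$, converge to a Poisson process. Its intensity is the density of states of the tree. The same holds along any sequence of regular graphs with boundedly many cycles of each length (Theorem~\ref{poisson} and Corollary~\ref{rrg}).
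\end{enumerate}

The cascades are introduced in Section~\ref{cascades}. Sections~\ref{moments} and~\ref{boundary} provide the two estimates which make up for the lack of independence in our smoothing inequality. Localization is proved in Section~\ref{girth} and the Poisson limit in Section~\ref{limit}.

\section{Green function cascades}\label{cascades}

All graphs are simple, with degrees at most $K+1$. Unless otherwise stated, $\im z>0$. We fix $E$ and $s\in(0,1)$. Constants $c,C>0$ may change from line to line and depend only on $K,p,s,E$. The symbol $\esp_A$ stands for integration over $(V_x)_{x\in A}$, the other variables being frozen, and $\|\cdot\|$ is the $\ell^2$ norm. If $G^{(x)}$ is the Green function of the graph deprived of $x$, Schur's formula reads
\begin{equation}\label{schur}
G(x,x;z)=\frac1{V_x-v_x(z)},\qquad v_x(z)=z+\sum_{y,y'\sim x}G^{(x)}(y,y';z).
\end{equation}
The variable $v_x(z)$ does not depend on $V_x$, and $\im v_x(z)\ge\im z$.

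There is a constant $C_1\ge1$ such that, if $V$ has density $p$,
\begin{equation}\label{onesite}
c\,\jb{\zeta}^{-s}\le\esp|V-\zeta|^{-s}\le C_1\jb{\zeta}^{-s}\qquad(\zeta\in\mathbb C).
\end{equation}
The lower bound follows from $|V-\zeta|\le\jb V\jb\zeta$. The upper bound is clear for $|\zeta|\le2$. For $|\zeta|>2$, split the integral at $|t|=|\zeta|/2$ and use $p(t)\le C\jb\zeta^{-1}\jb t^{-2}$ on the outer part.

\subsection{Cascades along a path}

Let $\tree_+$ be the tree with root $o$ in which every vertex has $K$ children. We write $|w|=d(o,w)$ and $\Gamma(z)=G_{\tree_+}(o,o;z)$. By~\eqref{schur},
\begin{equation}\label{rde}
\Gamma(z)=\Bigl(V_o-z-\sum_{j=1}^K\Gamma_j(z)\Bigr)^{-1},
\end{equation}
where the $\Gamma_j(z)$ are independent copies of $\Gamma(z)$, independent of $V_o$. In particular $\esp|\Gamma(z)|^s\le C_1$.

Let $w_1,\dots,w_m$ be a path in a tree. Eliminating the other vertices gives
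\begin{equation}\label{path}
|G(w_1,w_m;z)|=|\det J|^{-1}.
\end{equation}
Here $J$ is the tridiagonal matrix with off-diagonal entries~1 and diagonal entries $V_{w_j}-\sigma_j$, and $\sigma_j$ is the sum of $z$ and of the root Green functions of the branches attached to the path at $w_j$. If $J^{(j)}$ is $J$ without its $j$th row and column, then $\det J=(V_{w_j}-\zeta)\det J^{(j)}$, where $\zeta$ does not depend on $V_{w_j}$. Hence
\begin{equation}\label{cut}
\esp_{\{w_j\}}|\det J|^{-s}\le C_1|\det J^{(j)}|^{-s}.
\end{equation}

For a non-random $\sigma\in\mathbb C^m$ set $f_m(\sigma)=\esp|\det J|^{-s}$. Also set $\beta_m(z)=\esp f_m(\sigma)$, where this time the $\sigma_j$ are independent, each being the sum of $z$ and of $K-1$ independent copies of $\Gamma(z)$.

\begin{lemma}\label{blocks}
The function $f_m$ is bounded and continuous. Moreover, on $\tree$ as well as on $\tree_+$, if $|w|=m-1$ then
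$$c\,\beta_m(z)\le\esp|G(o,w;z)|^s\le C\beta_m(z).$$
\end{lemma}

\begin{proof}
By~\eqref{cut}, $f_m\le C_1^m$. The same bound with an exponent in $(s,1)$ shows that the variables $|\det J|^{-s}$, $\sigma\in\mathbb C^m$, are uniformly integrable. Since $\det J\ne0$ almost surely, continuity follows.

The expectation of $|G(o,w;z)|^s$ is obtained from $\beta_m(z)$ by adding, once or twice, an independent copy of $\Gamma=\Gamma(z)$ to one of the $\sigma_j$. By~\eqref{onesite}, such an addition multiplies $\esp_{\{w_j\}}|\det J|^{-s}$ by a factor between $c\jb\Gamma^{-s}$ and $C\jb\Gamma^s$. Finally $\esp\jb\Gamma^s\le1+C_1$ and, by Jensen's inequality, $\esp\jb\Gamma^{-s}\ge(1+C_1)^{-1}$.
\end{proof}

Factorizations of this kind are used in~\cite{AW2}.

\subsection{Two cascades in the same scenery}\label{simult}

If $\Gamma$ and $\Gamma'$ obey~\eqref{rde} with the same potential and with parameters $z$ and $z'$, then
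$$\Gamma-\Gamma'=\Gamma\Gamma'\Bigl(z-z'+\sum_{j=1}^K(\Gamma_j-\Gamma'_j)\Bigr).$$
As for the simultaneous cascades of \cite[Section~2.2]{BP}, the difference solves a linear equation whose weights are made of the solutions themselves. We use a form of this relation which survives the presence of cycles. If $\psi$ is finitely supported and $(H-z)\psi=\delta_x+a$, then
\begin{equation}\label{smooth}
G(x,y;z)=\psi(y)-\sum_wa(w)\,G(w,y;z).
\end{equation}
We shall take for $\psi$ a Green function of a tree at $E+\mi\eta$, with the same potential. The weights $a(w)$ are then of order $\eta|\psi(w)|$, apart from boundary terms.

If the weights were independent of $G$, the usual condition $\sum_w\esp|a(w)|^s<1$ would bound the moment of order $s$ of $G$, and \eqref{sub} would provide it for small $\eta$. But $a$ and $G$ depend on the same variables, and they may be large for the same reason. Lemma~\ref{tilt} shows that such coincidences use up only a part of the gain $\eta^s$. Proposition~\ref{tube} shows that the mean of $|a(w)|^s$ is controlled by $\mathrm O(d(x,w)+1)$ variables, few enough to be resampled in $G$.

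\subsection{Examples}\label{examples}

By~\eqref{path}, all energies are subcritical when $K\sup_\zeta\esp|V-\zeta|^{-s}<1$. This is the strong disorder regime of~\cite{AM}.

In general, Aizenman and Warzel~\cite{AW2} consider, for almost every $E$,
$$\varphi(E)=\lim_{s\uparrow1}\ \lim_{\eta\downarrow0}\ \lim_{|w|\to\infty}\frac1{|w|}\log\esp|G(o,w;E+\mi\eta)|^s .$$
Under a mild regularity assumption on $p$, their Theorem~3.2 shows that $E$ is subcritical if $\varphi(E)<-\log K$. They also prove that $\im\Gamma(E+\mi0)>0$ almost surely for almost every $E$ such that $\varphi(E)>-\log K$, so that these energies carry absolutely continuous spectrum. These facts explain the scope of~\eqref{sub}; our proofs do not use them.

\section{Moments of order less than 1}\label{moments}

The first lemma is classical \cite{AM,ASFH}. We recall its proof because we need it for dependent variables.

\begin{lemma}\label{apriori}
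Suppose that, under a probability $\mathbb Q$, each of $V_x$ and $V_y$ has a conditional density bounded by $D$ given the rest of the potential. Then $\mathbb Q(|G(x,y;z)|>t)\le12D/t$ for $t>0$. Consequently $\esp_{\mathbb Q}|G(x,y;z)|^{s'}\le C_{s'}D^{s'}$ for $0<s'<1$.
\end{lemma}

\begin{proof}
For $x=y$ use~\eqref{schur}. For $x\ne y$, Schur's formula gives $|G(x,y;z)|=|b|/|XY-b^2|$, where $X-V_x$, $Y-V_y$ and $b$ depend neither on $V_x$ nor on $V_y$. Suppose that this quantity exceeds $t$. If $|Y|\ge|b|/2$, then $|X-b^2/Y|<2/t$. If $|X|\ge|b|/2$, then $|Y-b^2/X|<2/t$. In the remaining case $|XY-b^2|\ge3|b|^2/4$, hence $|b|<4/(3t)$ and $|X|<2/t$. Each of these three events confines one variable to an interval of length $4/t$ determined by the others.
\end{proof}

In the next lemma $G_0$ and $G$ are Green functions of two graphs, possibly different, at possibly different parameters. The vertices $u,v$ belong to the graph of $G$ and may coincide. If one of them also belongs to the graph of $G_0$, it carries the same variable in both. All other values of the potentials are arbitrary.

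\begin{lemma}\label{tilt}
There is $\kappa\in(0,s)$ such that, if the parameter of $G_0$ has imaginary part $\eta\in(0,1]$, then for all $x,w$
$$\esp_{\{u,v\}}\Bigl(|G_0(x,w)|^s\,\jb{V_v}^s\,|G(u,v)|^s\Bigr)\le C\eta^{\kappa-s}\,\esp_{\{u,v\}}|G_0(x,w)|^s .$$
\end{lemma}

\begin{proof}
As a function of a single value $t$ of the potential, $G_0(x,w)$ has the form $F(t)=(\alpha t+\alpha')/(t-\zeta)$ with $\im\zeta\ge\eta$. There are $c_0,C_0>0$ such that $\Proba(|V|\le C_0,\ |V-\theta|\ge c_0)\ge1/2$ for all $\theta\in\mathbb C$. Take for $\theta$ the zero of the numerator of $F$, or any number if $\alpha=0$. If $|t'|\le C_0$ and $|t'-\theta|\ge c_0$, then
$$\frac{|t-\theta|}{|t'-\theta|}\le C\jb t\qquad\text{and}\qquad\frac{|t'-\zeta|}{|t-\zeta|}\le1+\frac{|t-t'|}{\eta}\le\frac{C\jb t}{\eta}.$$
Therefore $|F(t)|^s\le C\eta^{-s}\jb t^2\esp|F(V)|^s$.

We may suppose that $\esp_{\{u,v\}}|G_0(x,w)|^s>0$. Let $\mathbb Q$ be the law of $(V_u,V_v)$ biased by $|G_0(x,w)|^s$. Under $\mathbb Q$, the conditional density of either variable given the other is at most $C\eta^{-s}\jb t^2p(t)$. Fix $s'\in(s,1)$. By~\eqref{hyp} and Lemma~\ref{apriori},
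$$\esp_{\mathbb Q}|G(u,v)|^{s'}\le C\eta^{-ss'}\qquad\text{and}\qquad\esp_{\mathbb Q}\jb{V_v}^{ss'/(s'-s)}\le C\eta^{-s}.$$
H\"older's inequality yields
$$\esp_{\mathbb Q}\bigl(\jb{V_v}^s|G(u,v)|^s\bigr)\le C\eta^{-s^2-s(1-s/s')}.$$
This is the assertion, with $\kappa=s^2(1/s'-1)$.
\end{proof}

\section{Arbitrary boundary conditions}\label{boundary}

\textbf{From now on $E$ is subcritical, with exponent $s$.} By Lemma~\ref{blocks} there are $M<\infty$ and points $z_n=E+\mi\eta_n$, with $1\ge\eta_n\downarrow0$, such that
\begin{equation}\label{M}
\sum_{w\in\tree_+}\esp|G_{\tree_+}(o,w;z_n)|^s\le M\qquad\text{and}\qquad\sum_{m\ge1}K^m\beta_m(z_n)\le M.
\end{equation}

\subsection{Attraction by the fixed point}

By an \emph{$r$-branch} we mean a rooted tree which coincides with $\tree_+$ down to depth $r$, carries the random potential of $\tree_+$ down to that depth, and carries an arbitrary non-random real potential below it.

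\begin{lemma}\label{attract}
For each $n$ there is $r_n\ge1$ such that the root Green function $\Gamma'$ of any $r_n$-branch satisfies
$$\esp|\Gamma'(z)-\Gamma(z_n)|^s\le C\eta_n^\kappa\qquad\text{whenever }|z-E|\le\eta_n.$$
\end{lemma}

\begin{proof}
Let $H'$ and $G'$ be the operator and the Green function at $z$ of an $r$-branch. Set $\psi=G_{\tree_+}(o,\cdot\,;z_n)$ and $\psi_r=\psi\ind_{\{|w|<r\}}$. Then
$$(H'-z)\psi_r=\delta_o+(z_n-z)\psi_r+\sum_{(w,w')}\bigl(\psi(w)\delta_{w'}-\psi(w')\delta_w\bigr),$$
where $(w,w')$ runs over the edges with $|w|=r-1$ and $|w'|=r$. By~\eqref{smooth},
\begin{multline*}
\Gamma(z_n)-\Gamma'(z)=(z_n-z)\sum_{|w|<r}\psi(w)G'(w,o)\\+\sum_{(w,w')}\bigl(\psi(w)G'(w',o)-\psi(w')G'(w,o)\bigr).
\end{multline*}
All the vertices in this formula have depth at most $r$, so Lemma~\ref{tilt} applies to each product. Since $t\mapsto t^s$ is subadditive and $|z_n-z|\le2\eta_n$, we get
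$$\esp|\Gamma(z_n)-\Gamma'(z)|^s\le CM\eta_n^\kappa+C\eta_n^{\kappa-s}\sum_{|w|\ge r-1}\esp|\psi(w)|^s.$$
By~\eqref{M}, the last sum is at most $\eta_n^s$ for $r$ large.
\end{proof}

\subsection{Integration over a tube}

Let $B$ be the ball of center $x$ and radius $R$ in $\tree$, and $G_B$ the Green function of the finite tree $B$. Given $r$ and $w\in B$, let $A_w$ be the set of vertices of $B$ at distance at most $r+1$ from the path joining $x$ to $w$.

\begin{proposition}\label{tube}
There exist $r$, $\gamma>0$ and $\eta_*\in(0,1]$ with the following property. For all $R$, all $w\in B$, all $z$ with $|z-E|\le\eta_*$, and \emph{all} values of the potential outside $A_w$,
$$\esp_{A_w}|G_B(x,w;z)|^s\le CK^{-d}\e^{-\gamma d}\qquad\text{and}\qquad\#A_w\le C(d+1),$$
where $d=d(x,w)$.
\end{proposition}

\begin{proof}
By~\eqref{M}, for each $n$ there is $m\le\lceil4KC_1M\rceil$ such that
\begin{equation}\label{quarter}
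C_1K^{m+1}\beta_m(z_n)\le1/4 .
\end{equation}
After passing to a subsequence, $m$ does not depend on $n$.

Let $|z-E|\le\eta_n$, and let each of $\sigma'_1,\dots,\sigma'_m$ be the sum of $z$ and of the root Green functions of $K-1$ $r_n$-branches, all branches being independent. By Lemma~\ref{attract}, the vector $\sigma'$ can be coupled with the vector $\sigma$ defining $\beta_m(z_n)$ so that $\esp|\sigma_j-\sigma'_j|^s\le C\eta_n^\kappa$. The laws of $\sigma$ form a tight family, and $f_m$ is bounded and continuous. So $\esp f_m(\sigma')-\beta_m(z_n)$ tends to $0$ as $n\to\infty$, uniformly in $z$ and in the branches. In view of~\eqref{quarter} we can fix $n$ such that, for all these choices,
\begin{equation}\label{half}
C_1K^{m+1}\esp f_m(\sigma')\le1/2 .
\end{equation}
We set $r=r_n$ and $\eta_*=\eta_n$. The bound on $\#A_w$ is then clear.

Let $x=w_0,\dots,w_d=w$ be the path, and $k=\max\{0,\lfloor(d-r)/(m+1)\rfloor\}$. For $0\le i<k$, call block $i$ the set of vertices $w_j$ with $i(m+1)<j<(i+1)(m+1)$. Two blocks are never adjacent, and at most $k+r+m+1$ vertices of the path lie in no block. Start from~\eqref{path} and integrate the potential at these vertices by means of~\eqref{cut}. What remains is a product of $k$ determinants. Integrating also over the blocks, we obtain the bound
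$$C_1^{k+r+m+1}\prod_{0\le i<k}f_m(\sigma^{(i)}),$$
where $\sigma^{(i)}$ is the part of $\sigma$ corresponding to block $i$.

If $w_j$ is in a block, then $1\le j\le d-r-1\le R-r-1$. So, the potential outside $A_w$ being frozen, the $K-1$ branches attached at $w_j$ are $r$-branches. They are all independent, and~\eqref{half} gives
$$\esp_{A_w}|G_B(x,w;z)|^s\le C_1^{r+m+1}\bigl(2K^{m+1}\bigr)^{-k}.$$
This is the assertion, with $\gamma=(\log2)/(m+1)$.
\end{proof}

\section{The case of large girth: a localization theorem}\label{girth}

\begin{theorem}\label{loc}
Let $E$ be subcritical, with exponent $s$. There exist $L$, $C$ and $\eta_0,\mu>0$ such that, for every finite or infinite $(K+1)$-regular graph of girth at least $L$, every vertex $x$, and every $z$ with $\im z>0$ and $|z-E|\le\eta_0$,
\begin{equation}\label{decay}
\sum_y\e^{\mu d(x,y)}\esp|G(x,y;z)|^s\le C .
\end{equation}
\end{theorem}

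Since $\tree$ is one of these graphs, the hypothesis is also necessary.

\begin{proof}
The numbers $\eta_0\le\eta_*$ and $R$ will be chosen at the end; until then the constants do not depend on them. Take $L=2R+2$, so that the ball $B$ of center $x$ and radius $R$ induces a tree isomorphic to a ball of $\tree$. Set $z_0=E+\mi\eta_0$, and let $\psi=G_B(x,\cdot\,;z_0)$, extended by $0$ outside $B$. Formula~\eqref{smooth} becomes
\begin{equation}\label{main}
G(x,y)=\psi(y)+(z-z_0)\sum_{w\in B}\psi(w)G(w,y)-\sum_{(w,w')}\psi(w)G(w',y),
\end{equation}
where $G=G(z)$ and $(w,w')$ runs over the edges with $w\in B$ and $w'\notin B$. Set $g(x,y)=\esp|G(x,y)|^s$. By Lemma~\ref{apriori}, $g$ is bounded.

Consider one term $\psi(w)G(u,y)$ of~\eqref{main}, where $u$ is $w$ or $w'$, and write $d=d(x,w)$ and $A=A_w\cup\{u\}$. We resample the potential on $A$, a device borrowed from~\cite{AENSS}. Let $\widehat V$ equal $V$ outside $A$ and an independent copy of $V$ on $A$. The corresponding Green function $\widehat G$ has the law of $G$, does not depend on $(V_v)_{v\in A}$, and satisfies
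\begin{equation}\label{resample}
G(u,y)=\widehat G(u,y)+\sum_{v\in A}G(u,v)\,(\widehat V_v-V_v)\,\widehat G(v,y).
\end{equation}
We have $|\widehat V_v-V_v|\le\jb{V_v}\jb{\widehat V_v}$. Moreover, the equation
$$(\widehat V_v-z)\widehat G(v,y)+\sum_{v'\sim v}\widehat G(v',y)=\ind_{\{v=y\}}$$
shows that
$$\jb{\widehat V_v}\,|\widehat G(v,y)|\le C\Bigl(\ind_{\{v=y\}}+\sum_{v':\,d(v,v')\le1}|\widehat G(v',y)|\Bigr).$$
On the other hand, by Lemma~\ref{tilt} followed by Proposition~\ref{tube}, for $v\in A$ and for all values of the potential outside $A$,
$$\esp_A\Bigl(|\psi(w)|^s\jb{V_v}^s|G(u,v)|^s\Bigr)\le C\eta_0^{\kappa-s}K^{-d}\e^{-\gamma d}.$$
The same bound holds for $\esp_A|\psi(w)|^s$, since $\eta_0^{\kappa-s}\ge1$. So, multiplying~\eqref{resample} by $\psi(w)$ and integrating first over $(V_v)_{v\in A}$, we get
\begin{equation}\label{decouple}
\esp|\psi(w)G(u,y)|^s\le C\eta_0^{\kappa-s}K^{-d}\e^{-\gamma d}\sum_{v\in A}\Bigl(\ind_{\{v=y\}}+\sum_{v':\,d(v,v')\le1}g(v',y)\Bigr).
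\end{equation}

We insert~\eqref{decouple} in~\eqref{main}. There are at most $2K^d$ vertices at distance $d$ from $x$, the set $A$ has at most $C(d+1)$ elements, and $|z-z_0|\le2\eta_0$. We obtain
\begin{equation}\label{linear}
g(x,y)\le C'\,\ind_{\{d(x,y)\le R+2\}}+\sum_{x'}k(x,x')\,g(x',y).
\end{equation}
Here $C'$ may depend on $\eta_0$ and $R$. The kernel $k\ge0$ does not depend on $y$, vanishes when $d(x,x')>R+2$, and satisfies
$$\sum_{x'}k(x,x')\le C\eta_0^\kappa\sum_{d\ge0}(d+1)\e^{-\gamma d}+C\eta_0^{\kappa-s}(R+1)\e^{-\gamma R}.$$
We choose $\eta_0$ so that the first term is at most $1/4$, and then $R$ so that the second one is at most $1/4$.

Inequality~\eqref{linear} holds at every vertex and can be iterated. The remainder tends to $0$ because $g$ is bounded. The term of order $j$ vanishes when $d(x,y)>(j+1)(R+2)$, and its sum over $y$ is at most $2^{-j}C'(K+1)^{R+3}$. This proves~\eqref{decay} with $\e^{\mu(R+2)}=3/2$.
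\end{proof}

\begin{corollary}
Let $I$ be a compact interval of subcritical energies. On every $(K+1)$-regular graph of large enough girth, $H$ almost surely has only pure point spectrum in $I$.
\end{corollary}

\begin{proof}
Cover $I$ by finitely many of the intervals given by Theorem~\ref{loc}. For $\lambda\in I$, the norm $\|G(\lambda+\mi\eta)\delta_x\|$ increases as $\eta\downarrow0$, and by~\eqref{decay} its limit is almost surely finite. Since the potential has a density, the criterion of Simon and Wolff~\cite{SW} shows that the spectral measure of each $\delta_x$ is almost surely pure point in~$I$.
\end{proof}

\section{A Poisson limit theorem}\label{limit}

Let $\graph_N$ be $(K+1)$-regular graphs with $N$ vertices, where $N\to\infty$ along some sequence. If $\lambda_1,\dots,\lambda_N$ are the eigenvalues of $H$ on $\graph_N$, set
$$\xi_N=\sum_{j=1}^N\delta_{N(\lambda_j-E)}.$$
In Sections~\ref{intensity} and~\ref{adding} we assume that
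\begin{equation}\label{good}
\begin{gathered}
\text{each $\graph_N$ has girth at least $L$, and, for each $r$, the proportion}\\
\text{of vertices whose ball of radius $r$ is a tree tends to $1$.}
\end{gathered}
\end{equation}

On a finite graph, a given real number is almost surely not an eigenvalue. So, by Fatou's lemma, the moment bound of Lemma~\ref{apriori} holds there for real $z$, and \eqref{decay} holds for real $z$ with $|z-E|<\eta_0$. We allow such values when the graph is finite.

\subsection{The intensity}\label{intensity}

\begin{lemma}\label{flat}
Let $z,z'\to E$. Uniformly over regular graphs of girth at least $L$ and over their vertices $x$, the variables $\|G(z)\delta_x\|$ are tight, and
$$\|G(z)\delta_x-G(z')\delta_x\|\to0\qquad\text{and}\qquad v_x(z)-v_x(z')\to0$$
in probability.
\end{lemma}

\begin{proof}
By~\eqref{decay}, $\esp\|\ind_{\{d(x,\cdot)\ge r\}}G(z)\delta_x\|^s\le C\e^{-\mu r}$ for all $r\ge0$. This gives tightness and disposes of the vertices far from $x$. For each of the boundedly many others, use
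$$|G(x,y;z)-G(x,y;z')|\le|z-z'|\,\|G(z)\delta_x\|\,\|G(z')\delta_y\|.$$
By~\eqref{schur} and Lemma~\ref{apriori}, the variables $1/G(x,x;z)=V_x-v_x(z)$ are tight. Hence the second limit follows from the first.
\end{proof}

\begin{lemma}\label{lln}
The density of states of the tree,
$$n(E)=\lim_{\eta\downarrow0}\frac1\pi\esp\im G_\tree(o,o;E+\mi\eta),$$
exists. Under~\eqref{good}, for each $u\in\mathbb R$,
$$\frac1N\sum_{x\in\graph_N}p\bigl(v_x(E+u/N)\bigr)\longrightarrow n(E)\qquad\text{in }L^1.$$
\end{lemma}

\begin{proof}
On $\tree$, Lemma~\ref{flat} shows that $v_o(E+\mi\eta)$ converges in probability to a variable $v_*$. This variable is real, because $\im v_o(z)=\im z\,\|G(z)\delta_o\|^2/|G(o,o;z)|^2$. Now $v_o(z)$ is the sum of $z$ and of $K+1$ independent copies of $\Gamma(z)$. So any limit law of the tight family $\Gamma(E+\mi\eta)$ is carried by $\mathbb R$. It solves~\eqref{rde} with $z=E$, hence it is absolutely continuous. Therefore the law of $v_*$ is absolutely continuous, and $p$ is almost surely continuous at $v_*$.

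By~\eqref{schur}, $\pi^{-1}\esp_{\{o\}}\im G_\tree(o,o;z)$ is the Poisson integral of $p$ at the point $v_o(z)$. By bounded convergence, $n(E)$ exists and equals $\esp p(v_*)$.

Fix $\eta>0$. By the Combes--Thomas estimate~\cite{CT}, $v_x(E+\mi\eta)$ is approximated, uniformly in the graph and the potential, by the same quantity computed in the ball of radius $r$ around $x$, as $r\to\infty$. These approximations are independent for vertices at distance more than $2r$, and by~\eqref{good} most of them have the same law as on $\tree$. So the empirical law of $(v_x(E+\mi\eta))_{x\in\graph_N}$ converges weakly, in probability, to the law of $v_o(E+\mi\eta)$ on $\tree$. Letting $\eta\downarrow0$ and using Lemma~\ref{flat}, we see that the empirical law of $(v_x(E+u/N))_{x\in\graph_N}$ converges in the same sense to the law of $v_*$. As $p$ is bounded and almost surely continuous at $v_*$, the assertion follows.
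\end{proof}

\subsection{Adding an eigenvalue}\label{adding}

\begin{lemma}\label{stieltjes}
Let $\theta_N$ be random finite real measures on $\mathbb R$ whose distribution functions $F_N$ are bounded by a common constant. Suppose that $\int(t-\zeta)^{-1}\theta_N(\dif t)\to0$ in probability whenever $\im\zeta>0$. Then $\theta_N(h)\to0$ in probability for all $h\in C^1_c(\mathbb R)$.
\end{lemma}

\begin{proof}
By integration by parts and conjugation, $\int F_N(t)(t-\zeta)^{-2}\dif t\to0$ in probability for all $\zeta\notin\mathbb R$. A bounded function orthogonal to all these kernels has a constant Poisson integral, hence is constant. So the kernels span a dense subspace of the functions of $L^1(\mathbb R)$ with zero integral. It remains to write $\theta_N(h)=-\int F_Nh'$ and to approximate $h'$.
\end{proof}

For $u\in\mathbb R$ and $x\in\graph_N$, let $\xi_N^{x,u}$ be the process obtained from $\xi_N$ when $V_x$ is replaced by $v_x(E+u/N)$. This choice makes $E+u/N$ an eigenvalue. We show that it has no other visible effect.

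\begin{lemma}\label{palm}
Under~\eqref{good}, for $h\in C_c^1(\mathbb R)$ and $u\in\mathbb R$,
$$\xi_N^{x,u}(h)-\xi_N(h)-h(u)\longrightarrow0$$
in probability, uniformly in $x$.
\end{lemma}

\begin{proof}
Take any sequence of vertices $x=x_N$. Set $\lambda=E+u/N$ and $z=E+\zeta/N$ with $\im\zeta>0$, and let $H^*$ be the modified operator. By~\eqref{schur},
$$\frac{\det(H^*-z)}{\det(H-z)}=\frac{v_x(\lambda)-v_x(z)}{V_x-v_x(z)}=1-\frac{G(x,x;z)}{G(x,x;\lambda)}.$$
Take the logarithmic derivative in $z$, use the resolvent identity, and divide by $N$. This gives
$$\int\frac{(\xi_N^{x,u}-\xi_N)(\dif t)}{t-\zeta}=\frac1{u-\zeta}\cdot\frac{\sum_yG(x,y;z)^2}{\sum_yG(x,y;z)\,G(x,y;\lambda)}.$$
By Lemma~\ref{flat}, both sums differ from $\|G(\lambda)\delta_x\|^2$ by a quantity which tends to $0$ in probability. Moreover
$$\|G(\lambda)\delta_x\|^{-2}\le\|(H-\lambda)\delta_x\|^2=(V_x-\lambda)^2+K+1,$$
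and the right hand side is tight. So the ratio of the two sums tends to $1$ in probability. By interlacing, the distribution function of $\xi_N^{x,u}-\xi_N-\delta_u$ is bounded by $2$, and Lemma~\ref{stieltjes} applies.
\end{proof}

\subsection{The limit theorem}

\begin{theorem}\label{poisson}
Let $E$ be subcritical. Suppose that, for each $\ell$, the number of cycles of length $\ell$ in $\graph_N$ is bounded in $N$. Then $\xi_N$ converges in law, for the vague topology, to the Poisson process of intensity $n(E)\,\dif u$.
\end{theorem}

\begin{proof}
Suppose first that~\eqref{good} holds. We check, in the limit, Mecke's equation~\cite{Me} for the Poisson process.

Let $(\phi_j)$ be an orthonormal basis of eigenvectors, and freeze the potential outside $x$. The function $v_x$ is rational and increases between its poles. By~\eqref{schur}, the spectral measure of $\delta_x$ gives the mass $1/v_x'(\lambda)$ to each solution of $v_x(\lambda)=V_x$, and charges no other point. A change of variables yields the usual spectral averaging formula: for Borel $F\ge0$,
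$$\esp_{\{x\}}\sum_j|\phi_j(x)|^2F(\lambda_j,V_x)=\int p\bigl(v_x(\lambda)\bigr)F\bigl(\lambda,v_x(\lambda)\bigr)\,\dif\lambda .$$
Let $f\in C^1_c(\mathbb R)$ be non-negative and $t\in[0,1]$. Summing over $x$, we get
\begin{equation}\label{mecke}
\esp\bigl(\xi_N(f)\,\e^{-t\xi_N(f)}\bigr)=\int f(u)\,\frac1N\sum_x\esp\Bigl(p\bigl(v_x(E+u/N)\bigr)\,\e^{-t\xi_N^{x,u}(f)}\Bigr)\dif u .
\end{equation}
Set
$$\Lambda_N(t)=\esp\e^{-t\xi_N(f)}\qquad\text{and}\qquad b(t)=n(E)\int f(u)\,\e^{-tf(u)}\,\dif u.$$
The left hand side of~\eqref{mecke} is $-\Lambda_N'(t)$. By Lemma~\ref{palm}, Lemma~\ref{lln} and bounded convergence, the right hand side is $b(t)\Lambda_N(t)+\mathrm o(1)$, with an error which is bounded uniformly in $t$ and $N$. Since $\Lambda_N(0)=1$, it follows that
$$\Lambda_N(1)\longrightarrow\exp\Bigl(-\int_0^1b(t)\,\dif t\Bigr)=\exp\Bigl(-n(E)\int\bigl(1-\e^{-f(u)}\bigr)\dif u\Bigr).$$
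This is the Laplace functional of the Poisson process. Taking $t=0$ in~\eqref{mecke} shows that, on any finite graph, the intensity of $\xi_N$ is at most $\|p\|_\infty\,\dif u$. So the convergence extends to all non-negative $f\in C_c(\mathbb R)$, and the theorem is proved under~\eqref{good}.

In the general case we remove the short cycles, that is, those of length less than $L$. Let $ab$ be an edge on a short cycle. For $N$ large there is an edge $a'b'$ which lies on no short cycle and is at distance at least $L$ from $ab$. Replace these two edges by $aa'$ and $bb'$. The graph remains simple and regular. A new cycle contains either an old path from $\{a,b\}$ to $\{a',b'\}$, or an old path from $a'$ to $b'$ other than the edge $a'b'$; in both cases it is not short. So the number of short cycles has decreased. After a bounded number of such switchings we reach graphs $\graph_N'$ which satisfy~\eqref{good}.

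Let $H'$, $G'$ and $\xi'_N$ refer to $\graph'_N$, with the same potential. The matrix $\Delta=H-H'$ has entries in $\{-1,0,1\}$ and is supported on $S\times S$, where $\#S$ is bounded. Take $z=E+\zeta/N$ with $\im\zeta>0$. From $G=G'-G'\Delta G$ we get, for $a\in S$,
$$\|G\delta_a\|\le\|G'\delta_a\|+\sum_{b,b'\in S}\|G'\delta_b\|\,|G(b',a)|,$$
and the right hand side is tight by Lemmas~\ref{flat} and~\ref{apriori}. Consequently
$$\Bigl|\int\frac{(\xi_N-\xi_N')(\dif t)}{t-\zeta}\Bigr|=\frac{|\Tr G'\Delta G|}N\le\frac1N\sum_{a,b\in S}\|G\delta_a\|\,\|G'\delta_b\|\longrightarrow0$$
in probability. The distribution function of $\xi_N-\xi_N'$ is bounded by the rank of $\Delta$. By Lemma~\ref{stieltjes}, $\xi_N(f)-\xi'_N(f)\to0$ in probability for $f\in C_c^1(\mathbb R)$. So $\xi_N$ and $\xi_N'$ have the same limit.
\end{proof}

\begin{corollary}\label{rrg}
Let $E$ be subcritical, and let $\graph_N$ be uniformly distributed among the simple $(K+1)$-regular graphs on $N$ vertices, independently of the potential. Then the conditional law of $\xi_N$ given $\graph_N$ converges in probability to the law of the Poisson process of intensity $n(E)\,\dif u$. In particular $\xi_N$ converges in law to this process.
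\end{corollary}

\begin{proof}
For each $\ell\ge3$, the number of cycles of length $\ell$ converges in law to a Poisson variable~\cite{Bo}, hence is tight. Given $\varepsilon>0$, choose $M_\ell$ so that this number exceeds $M_\ell$ with probability at most $\varepsilon2^{-\ell}$, for all $N$. With probability at least $1-\varepsilon$, the graph obeys all these bounds. Theorem~\ref{poisson} applies to every sequence of graphs which obey them, so the convergence is uniform over such graphs.
\end{proof}

\section{Final remarks on the mobility edge}

Theorem~\ref{loc} says that closing long cycles cannot destroy localization at a subcritical energy. It is an analogue, for the Anderson model, of one half of the locality of the percolation threshold studied in~\cite{BNP}. For percolation on graphs of large girth that half follows by counting paths. Here there is no such comparison, because a cycle changes the weights as well as the number of paths. We do not treat the other half, the persistence of extended states.

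Our method says nothing about energies where $\varphi(E)=-\log K$. The exponential factor in Proposition~\ref{tube} is what pays for the size of the resampled tube, and it is not available there. This leaves a natural question: are the eigenvalues on a random regular graph still asymptotically Poisson at the mobility edge itself?

\end{document}
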